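\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill\hphantom{.}\nobreak\hfill$\Box$}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Free constructions of BN-pairs\\ with a finite parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 14$ with $n\equiv 2 \pmod 4$ we construct thick generalized $n$-gons with finite lines and a strongly transitive automorphism group. So the restriction which the Feit--Higman theorem puts on the Weyl group of a BN-pair fails as soon as one of the two parameters may be infinite.
\end{abstract}

\section{Introduction}

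The geometries of Coxeter type of Tits~\cite{Tit:81} are assembled from generalized polygons, and these behave in two very different ways. Finite thick generalized $n$-gons with $n\geq 3$ only exist for $n\in\{3,4,6,8\}$, by Feit and Higman~\cite{FH}. Those that come from a BN-pair belong to groups of Lie type, see~\cite{BVM}.

Infinite polygons, on the other hand, can be built freely. In this way Tits~\cite{Tit:77} obtained BN-pairs with any finite dihedral Weyl group, and Tent~\cite{Ten:00,Ten:11} obtained many more by amalgamation. Struyve~\cite{Str} extended free constructions and Fra\"iss\'e limits to geometries of higher rank. Such constructions rely on an unlimited supply of unused elements, and the polygons they create have both parameters infinite.

Tits asked whether there is anything in between: can a thick polygon have finitely many points on a line and infinitely many lines through a point? (See~\cite[Appendix E, Problem 5]{VM}.) For quadrangles with at most five points per line this is ruled out by Cameron, Brouwer and Cherlin~\cite{Cam,Bro,Che}, and for hexagons with certain subhexagons by Bishnoi and De Bruyn~\cite{BD1,BD2}. We consider the group-theoretic form of the question, and show that such a polygon can even be the building of a BN-pair.

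\begin{theorem}\label{thm:main}
Let $n\geq 14$ with $n\equiv 2\pmod 4$, and let $k\geq 32$ be a power of two. There is a countable generalized $n$-gon, with $k$ points on each line and infinitely many lines through each point, whose automorphism group is strongly transitive.
\end{theorem}

A group acting strongly transitively on a thick building has a BN-pair formed by the stabilizers of a chamber and of an apartment containing it (see~\cite[Chapter 6]{AB}). This gives the following.

\begin{cor}
For such $n$ and $k$ there is a group with a BN-pair whose Weyl group is dihedral of order $2n$, and whose two maximal parabolic subgroups containing $B$ satisfy $[P_1:B]=k$ and $[P_2:B]=\aleph_0$.
\end{cor}

Our proof does not cover $n=6$, $n=10$ or the multiples of four.

There are two difficulties. The first is that one may run out of points on a line. We avoid this by deciding in advance which pairs of points will be non-opposite. The second is that, once lines are finite, an apartment generates an infinite subpolygon which depends on infinitely many of these decisions. All apartments have to generate isomorphic subpolygons, including the apartments inside such a subpolygon. We therefore first build a self-similar polygon $F$, in which later decisions are copied from earlier ones.

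The function $\delta$ below adapts the predimensions of Hrushovski~\cite{Hru} and Tent~\cite{Ten:00}, and the last step is the usual back-and-forth argument, as in~\cite{Ten:11,Str}. The group acting on $F$ is an amalgam of finite groups, like the collineation group of the free projective plane on four points~\cite{San}.

Section~\ref{section:def} fixes the terminology. Section~\ref{section:ext} introduces the intermediate objects and three ways of extending them. The polygon $F$ is built in Section~\ref{section:F}, and Theorem~\ref{thm:main} is proved in Section~\ref{section:hom}.

\section{Definitions}\label{section:def}

Throughout, $n=2m$ with $m\geq 7$ odd, and $k\geq32$ is a power of two.

\subsection{Configurations}

A \emph{configuration} is a countable set of \emph{points} with a family of $k$-element subsets, called \emph{lines}. A \emph{subconfiguration} consists of a set of points and some of the lines contained in this set. Unions and intersections are taken for points and lines separately.

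A \emph{path} is a path in the incidence graph, without repeated vertices, from a point to a point. Its \emph{length} is its number of lines. The points it visits are its \emph{junctions}, the first and last of these are its \emph{ends}, and the remaining points on its lines are \emph{loose}. All its points except the ends are \emph{inner}. We use similar terms for cycles, and regard paths and cycles as subconfigurations. An \emph{apartment} is a cycle of length $2m$. A path to a line $L$ is a path with an end on $L$ which does not use $L$.

The distance $d$ between two points or lines is the least length of a path between them. Two lines are \emph{remote} if their distance is at least $m-1$. A subconfiguration is \emph{convex} if it contains each path of length at most $m-1$ between two of its points. The \emph{hull} of two lines is the smallest convex subconfiguration containing them.

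A \emph{generalized $n$-gon} has an incidence graph of diameter $n$ and girth $2n$. A group of automorphisms is \emph{strongly transitive} if it is transitive on the pairs formed by an apartment and an incident junction and line of it.

\subsection{Sparse configurations}

For a finite configuration $Y$ with $v$ points and $\ell$ lines we put
$$\delta(Y)=\ell+(m-1)(v+\ell-k\ell).$$
The last factor is the Euler characteristic of the incidence graph, which for a forest is the number of components. Clearly $\delta(Y\cup Y')+\delta(Y\cap Y')=\delta(Y)+\delta(Y')$.

To \emph{attach an arc} to two points is to join them by a path of length $m-1$ with new lines and new, pairwise distinct, inner points. Adding a line which has $j$ points in $Y$ changes $\delta$ by $m-j(m-1)$. Adding the lines of a path one by one, we find:
\begin{itemize}
\item[($*$)] Adding to $Y$ a path of length $\ell\leq m-1$, with ends in $Y$ but not contained in $Y$, changes $\delta$ by at most $\ell-(m-1)$. The change is zero exactly when we attach an arc.
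\end{itemize}

A configuration is \emph{sparse} if $\delta(Y)\geq 2m$ for each finite subconfiguration $Y$ containing a cycle. Its cycles then have length at least $2m$. In particular there is at most one path of length at most $m-1$ from a point to a point or line, and a path of length $m$ is a shortest path between its ends. We use this without further mention. Checking forests, one also sees that $\delta(Y)\geq 2m$ if $Y$ contains two remote lines, and $\delta(Y)\geq 2m-2$ if $Y$ contains two points at distance at least $m$.

A subconfiguration $A$ of a sparse configuration $X$ is \emph{strong} if $\delta(Y\cap A)\leq\delta(Y)$ for all finite $Y\subseteq X$. This notion is transitive, and the empty configuration is strong. By ($*$), a strong subconfiguration contains all paths of length at most $m-2$ between its points.

We call $A$ \emph{tight} if it is an increasing union of finite subconfigurations $A_i$ with $\delta(A_i)=2m$, each containing two lines remote in $X$. Then $A$ is strong, since for large $i$
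$$\delta(Y)-\delta(Y\cap A)=\delta(Y\cup A_i)-\delta(A_i)\geq0.$$

\begin{lemma}\label{lem:remove}
Let $A$ be strong in $X$, and let $\cM$ be a finite non-empty set of lines not in $A$. Call a point \emph{bound} if it lies in $A$ or on at least two lines of $\cM$. Then $\cM$ contains a line with at most one bound point, or two lines with two bound points each whose common point lies neither in $A$ nor on a third line of $\cM$.
\end{lemma}
\proof
Put $c(x)=1$ for $x\in A$, and $c(x)=1-1/e$ for any other point on $e\geq1$ lines of $\cM$. As $A$ is strong,
$$\sum_{L\in\cM}\Big(m-(m-1)\sum_{x\in L}c(x)\Big)\geq 0.$$
Suppose that the lemma fails. A line with $b\geq 3$ bound points contributes at most $m-(m-1)b/2<-b/2$. A line with two bound points, of which $j$ have $c(x)=1/2$, contributes at most $j/2$, and less than zero if $j=0$. Each of these $j$ points lies on a line of the first kind. So the sum is negative, a contradiction.
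\qed

We refer to such a line or pair of lines as a \emph{removable piece}.

\section{Free constructions with finite lines}\label{section:ext}

\subsection{Intermediate objects}

A \emph{structure} is a sparse configuration in which each point is on a line, together with a symmetric relation $\perp$ on its points, the \emph{orthogonality}, with the following two properties.
\begin{itemize}
\item[(D)] Points at distance at most $m-1$ are orthogonal. Points at distance $m$ are not.
\item[(U)] If $d(x,L)\geq m-1$, then the point $x$ is orthogonal to a unique point of the line $L$.
\end{itemize}
The second half of (D) follows from the first half and (U). Conversely (D) implies (U) when $d(x,L)=m-1$. So, given (D), Property (U) says that $\perp$ induces a bijection between any two remote lines. A strong subconfiguration without isolated points is again a structure.

A \emph{gap} is a pair of orthogonal points at distance more than $m$. If a structure has an apartment and no gaps, then each point is at distance at most $m-1$ from each line, so it is a generalized $2m$-gon.

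We will consider groups acting on structures, in which certain involutions are designated as \emph{reflections}. The following properties will be maintained.
\begin{itemize}
\item[(R1)] A reflection fixes no line. Any other involution fixes no point.
\item[(R2)] If $\rho$ is a reflection, then $x\perp\rho x$ for all $x$. If $\iota$ is any other involution, then $x\perp\iota x$ only if $d(x,\iota x)\leq m-2$.
\item[(R3)] Two distinct fixed points of a reflection are not orthogonal.
\end{itemize}
Note that (R1) alone implies that two fixed points of a reflection are at distance at least $m$.

\subsection{Extension procedures}

\paragraph{Procedure A -- Filling gaps.}
We attach one arc to each gap in a given set of gaps of a structure $X$. If we take all gaps, the resulting configuration is denoted by $X^+$.

\begin{prop}\label{prop:A}
A configuration $X'$ obtained in this way is sparse, and $X$ is strong in it. Properties (D) and (U) remain true for points and lines of $X$ when distances are measured in $X'$.
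\end{prop}
\proof
The pair of ends of an arc is strong in the arc, so $\delta(Y)\geq\delta(Y\cap X)$ for finite $Y\subseteq X'$. Suppose that $\delta(Y)<2m$. Then $Y\cap X$ is a forest. It is empty, or a tree with at most $m$ lines, or the disjoint union of a point with a point or line. In the first two cases it contains no gap. In the last case it contains at most one, by (U). Hence $Y$ has no cycle.

A new path of length at most $m$ between old points is an arc, possibly prolonged by an old line. The ends of an arc are orthogonal, and those of a prolonged arc are not, by (U).
\qed

It remains to define $\perp$ on the new points. By Proposition~\ref{prop:A} it suffices to do so in such a way that $X\cup\gamma\cup\gamma'$ is a structure for any two arcs $\gamma,\gamma'$. The next two procedures serve this purpose. The first is stated in a form which also applies to amalgams.

\paragraph{Procedure B -- Comparing new points with old ones.}
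Let $X\cup Y$ be a sparse configuration, where $X$ and $Y$ have no isolated points and $A=X\cap Y$ is strong in $Y$. Let $A\subseteq W\subseteq X$. Suppose that $\perp$ is given on $(A\times X)\cup(Y\times W)$, and satisfies (D) and (U) as far as it is defined. Assume moreover:
\begin{itemize}
\item[(B1)] Each path in $X$ of length at most three with ends in $W$ lies in $W$.
\item[(B2)] Between a line of $Y$ not in $A$ and a line of $X$ not in $W$ there are at most four paths of length at most $m$ with both ends outside $W$.
\end{itemize}

\begin{prop}\label{prop:B}
The relation extends to $Y\times X$ so that (D) and (U) hold.

Suppose in addition that $Y$ is an arc, reversed by a reflection $\rho$ which preserves all the data and fixes no line, and that no fixed point in $W$ is orthogonal to the midpoint of $Y$. Then the extension can be chosen $\rho$-invariant, with no fixed point in $X$ orthogonal to the midpoint.
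\end{prop}
\proof
A \emph{row} for a point $y\in Y$ is a set $R(y)$ of points of $X$ which, taken as the set of points orthogonal to $y$, agrees with the given relation and with (D), and meets each line $M$ of $X$ with $d(y,M)\geq m-1$ once. The points of $A$ already have rows. Rows for two points of a line $L$ are \emph{compatible} if they share no point $x$ with $d(x,L)\geq m-1$.

For $y\notin A$, let $I(y)$ be the set of points of $X$ which are orthogonal to $y$ by (D) or by the given relation. We make three observations.
\begin{enumerate}
\item[(i)] A line $M$ of $X$ not in $W$ has at most one point in $W$, and there is at most one collinear pair in $(M\setminus W)\times(W\setminus M)$. This follows from (B1).
\item[(ii)] If $d(y,M)\geq m-1$, then $M$ has at most one point in $I(y)$. This is given if $M$ is in $W$. Otherwise one of two such points would be at distance $m-1$ from $y$ by (i), and the other at distance $m$.
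\item[(iii)] If $y,y'$ are distinct points of a line $L$ of $Y$, and $x\in I(y)$ has $d(x,L)\geq m-1$, then $x$ is in no row for $y'$. Indeed, either $x\in W$ and (U) applies, or $d(x,y')=m$.
\end{enumerate}

\emph{Step 1: a point $z\in Y\setminus A$ has a row compatible with given rows for at most two points collinear with $z$.}
Let $\cM$ be the set of lines of $X$ missing $I(z)$. They are not in $W$, and are at distance at least $m$ from $z$. We exclude a point of such a line $M$ if it is in $W$ or in one of the given rows, is at distance $m$ from $z$, or is collinear with a point of $I(z)$. By (B2), at most five points of $M\setminus W$ are at distance $m$ from $z$; here we allow for a path through the possible point of $A$ on a chosen line through $z$. With (i), at most nine points of $M$ are excluded.

We need a set of non-excluded points meeting each line of $\cM$ once. Its union with $I(z)$ is then the required row, by (ii) and (iii). By compactness we may take $\cM$ finite. Delete a removable piece, using Lemma~\ref{lem:remove} over the empty configuration, and apply induction. Each deleted line has at most one point on the remaining lines. If it contains no chosen point, we choose a non-excluded point on it which is not bound.

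Suppose that $z$ is fixed by $\rho$ and that no rows are given. Then we also exclude the fixed points, of which there is at most one per line. We take $\cM$ invariant, delete a piece together with its image, and make our choices for one line in each orbit. This yields an invariant row without fixed points.

\emph{Step 2: compatible rows for at most two points of a line $L$ not in $A$, including its point in $A$ if there is one, extend to rows for all points of $L$ such that (U) holds for $L$.}
Now let $\cM$ be the set of lines of $X$, not in $W$, which are remote from $L$. We have to colour their points with the points of $L$, bijectively on each line. The points of the given rows $R(y)$, and of the sets $I(y)$ for the other $y\in L$, are precoloured by $y$. By compatibility, (ii) and (iii), this precolouring is well defined and injective on each line of $\cM$. Such a line has at most $2+1+4=7$ precoloured points.

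For any other point $x$ we forbid the colour $y$ if $d(x,y)=m$, or if $y$ occurs in the precolouring of a line of $\cM$ through $x$. On a line $M$, apart from the colours in its own precolouring, this forbids at most five pairs $(x,y)$, by (B2) and (i).

Again we may take $\cM$ finite, delete a removable piece and colour the rest by induction, avoiding all forbidden pairs. If the piece has two lines and their common point is not precoloured, this point has to avoid at most $2(7+1+5)<k$ colours. After colouring it, each deleted line has $t\geq k-9$ points and $t$ colours left. There are $t$ pairwise disjoint bijections between them, so one of these avoids the five forbidden pairs.

This settles all pairs in $L\times X$, since those involving no line of $\cM$ are settled by (D) or by the given relation.

\emph{Conclusion.} By compactness it suffices to treat finitely many lines of $Y$. Lemma~\ref{lem:remove} builds these up from $A$ by removable pieces. For a single line we use Step 2. For a pair of lines we apply Step 1 to their common point, and then Step 2 twice. In the symmetric case we start with an invariant row for the midpoint, treat the junctions and then the lines of one half of the arc, and apply $\rho$.
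\qed

\paragraph{Procedure C -- Comparing two arcs.}
Let $\gamma$ and $\gamma'$ be arcs attached to distinct gaps of a structure $X$. Suppose that $\perp$ has been extended so that $X\cup\gamma$ and $X\cup\gamma'$ are structures. Let a group $Q$, possibly trivial, act on $Z=X\cup\gamma\cup\gamma'$, preserving $X$ and the given relation. Assume that $Q$ permutes the lines of the two arcs freely, contains at most one reflection, and satisfies (R1)--(R3) as far as $\perp$ is defined.

\begin{prop}\label{prop:C}
There is a $Q$-invariant extension of $\perp$ which makes $Z$ a structure satisfying (R1)--(R3).
\end{prop}
\proof
By Proposition~\ref{prop:A} the given relation satisfies (D) and (U) in $Z$. We settle all pairs at distance at most $m$ by (D). The other undecided pairs will be non-orthogonal unless we say otherwise.

Suppose first that a reflection $\rho\in Q$ interchanges the arcs. Then $Q=\langle\rho\rangle$, because a non-trivial element stabilizing $\gamma$ would be a second reflection. We claim that $d(x,\rho x)\neq m$ for each inner point $x$ of $\gamma$. Let $p,q$ be the ends of $\gamma$, and let a path of length $m$ from $x$ to $\rho x$ leave $\gamma$ at $p$. If it enters $\gamma'$ at $\rho p$, it is reversed by $\rho$, which then fixes its middle line. If it enters at $\rho q$, then $d(p,\rho q)\leq1$. Here $p\neq\rho q$, as the gaps are distinct. So $q$ is orthogonal to two points of a line of $X$ through $p$, against (U). This proves the claim.

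In this case we declare $z\perp\rho z$ for all inner junctions $z$.

Now, in general, let $z$ be an inner junction of one arc and $M$ a line of the other, with $d(z,M)\geq m$. At most one junction of $M$ is orthogonal to $z$. Otherwise these would be $\rho z$ and $\rho p$, for an end $p$ collinear with $z$; but $\rho p\perp p$, so (U) would give $d(\rho p,z)\leq m-1$. If no junction of $M$ is orthogonal to $z$, we make $z$ orthogonal to a loose point of $M$ which is not yet orthogonal to either junction next to $z$. Loose points of $M$ are at distance more than $m$ from $z$, so this respects (D). We do this for one line $M$ in each $Q$-orbit, and transport the choices.

Let $L\subseteq\gamma$ and $M\subseteq\gamma'$ be remote lines. The relation is now a partial bijection between them, which involves all four junctions. Loose points of $L$ are at distance more than $m$ from loose points of $M$, so we may complete the bijection as we like.

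This can be done equivariantly, with care needed only if $M=\iota L$ for an involution $\iota\in Q$. If $\iota$ is a reflection, we use $x\mapsto\iota x$. If not, then no junction $z$ of $L$ is orthogonal to $\iota z$. For an end this is (R2). For an inner junction, $\iota$ would otherwise fix the midpoint of a path of length $m-1$. So the relation $x\perp\iota x'$ is a partial pairing of the points of $L$. As $k$ is even, it extends to a full pairing.

Properties (D), (U) and (R2) now hold. So does (R3), since we have not declared two fixed midpoints orthogonal.
\qed

\section{A self-similar polygon}\label{section:F}

Call two remote lines \emph{saturated} if there are $k$ paths of length $m-1$ between them. Our completions will start from structures with the following property.
\begin{itemize}
\item[(S)] Two remote lines are saturated, or have at most two paths of length $m-1$ between them. In each apartment either all or none of the pairs of opposite lines are saturated.
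\end{itemize}

\subsection{Setting}

Let $K$ be the field of order $k$. The \emph{book} $\Theta_0$ consists of two disjoint lines $L_0=\{p_a\mid a\in K\}$ and $M_0=\{q_a\mid a\in K\}$, with an arc $\gamma_a$ from $p_a$ to $q_a$ for each $a$. We regard the arcs as copies of a single one. The group $H$ of maps $a\mapsto ua+b$ ($u\neq0$) then acts on the book by permuting the copies. It commutes with an involution $\sigma$ which reverses each arc.

The stabilizer in $H\times\langle\sigma\rangle$ of the apartment $\Sigma_0=L_0\cup\gamma_0\cup M_0\cup\gamma_1$ is $E=\langle h,\sigma\rangle$, where $h(a)=a+1$. We view $E$ as the stabilizer of $\{L_0,M_0\}$ in the dihedral group $D$ of order $4m$ acting on the junctions and lines of $\Sigma_0$. As $m$ is odd, $E$ permutes the other lines freely. So the loose points of $\Sigma_0$ can be identified $E$-equivariantly with $D\times_{\langle h\rangle}(L_0\setminus\{p_0,p_1\})$, and this extends the action of $E$ on $\Sigma_0$ to $D$. We make $\Sigma_0$ a structure by using (D) and declaring the $D$-images of the pairs $\{p_a,q_a\}$ orthogonal.

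Put
$$\Lambda=(H\times\langle\sigma\rangle)*_E D.$$
Place copies of $\Theta_0$ and $\Sigma_0$ at the vertices of the Bass--Serre tree, and glue them along its edges. This gives an infinite configuration $F_0$ on which $\Lambda$ acts. We call the copies its \emph{books} and \emph{standard apartments}. A book is adjacent to one apartment for each pair of its arcs, and an apartment to one book for each pair of its opposite lines. The vertices containing a given point or line form a subtree. The union over a subtree arises from the union over a smaller non-empty subtree by successively attaching arcs.

The \emph{reflections} of $\Lambda$ are the conjugates of $\sigma$. In an apartment of $\Theta_0$, the element $\sigma$ stabilizes only one of the $m$ pairs of opposite lines, as $m$ is odd. So $\sigma$ fixes only the vertex $\Theta_0$ and its neighbours. Reflections therefore correspond bijectively to the books they stabilize, and distinct reflections do not commute.

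\begin{prop}\label{prop:core}
There is a $\Lambda$-invariant orthogonality extending that of $\Sigma_0$ which makes $F_0$ a structure with Properties (S) and (R1)--(R3). Only the identity fixes both points of a gap, or both lines of an unsaturated remote pair.
\end{prop}
\proof
Two points of a book lie in a standard apartment, and we use its orthogonality. This makes each book a structure, and adjacent vertices give the same relation.

Let $\iota$ be an involution and $x$ a point or line such that $x$ and $\iota x$ lie in a common book. Then $\iota$ fixes a vertex containing both, and hence stabilizes a standard apartment containing both. There it is conjugate to $\sigma$, $h$ or $\sigma h$, and it is a reflection only in the first case. Inspection of $\Sigma_0$ gives (R1), and (R2) for such points $x$. The fixed points of $\sigma$ are the midpoints of the $\gamma_a$, which gives (R3).

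We record two facts. First, let $\Theta$ be a book adjacent to $\Sigma$, and let $p,q$ be the ends of an arc of $\Theta$ not in $\Sigma$. In each other book adjacent to $\Sigma$ they are inner points of the two arcs in $\Sigma$, so no other apartment of that book contains both. Hence no arc on the side of the tree away from $\Theta$ has ends $p,q$. If $Y$ is the union over a subtree containing $\Sigma$ but not $\Theta$, then a path in $Y$ of length at most $m-1$ between points of $\Sigma$ lies in $\Sigma$ or is a single arc. So \emph{$\{p,q\}$ is a gap of $Y$ whenever $Y$ is a structure}.

Second, let $\Theta_1,\dots,\Theta_j$ ($j\geq2$) be the books along a path in the tree; we call their union a \emph{chain}. An \emph{outer arc} of the chain is an arc of $\Theta_1$ or $\Theta_j$ not in the adjacent apartment on the path. Two points, or two lines, without a common book lie on outer arcs at the two ends of the chain joining their subtrees, and in the case of points they are inner. Now \emph{only the identity stabilizes $\Theta_1$, $\Theta_j$ and an outer arc}. Indeed, an element of $H$ stabilizing a pair and a third element of $K$ is trivial, and a reflection stabilizes only one book.

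We make all chains into structures by induction on $j$. Removing the outer arcs from a chain leaves a shorter chain, a book or an apartment $X$. By the first fact the outer arcs are attached to distinct gaps of $X$. It remains to compare outer arcs at opposite ends, for which we use Proposition~\ref{prop:C} on one pair in each $\Lambda$-orbit. By the second fact, the stabilizer $Q$ of the chain and the pair is trivial or generated by an involution interchanging the arcs. This defines $\perp$ on $F_0$, and (R2) holds.

The union $Y$ over a finite subtree whose leaves are books is now a structure, by induction on the number of books. It is sparse by the first fact and Proposition~\ref{prop:A}. Any two of its points or lines lie in a book or chain, from which $Y$ arises by attaching arcs with orthogonal ends. This gives (U) and the first half of (D). Hence $F_0$ is a structure.

Remote lines in a common book are opposite in a standard apartment. They are saturated, and every apartment in which they are opposite is standard. Likewise a gap of $F_0$ lies in no book. The last assertion of the proposition thus follows from the second fact.

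For (S), let $L$ and $M$ be remote lines on outer arcs $\gamma$ and $\gamma'$ at opposite ends of a chain. A path of length $m-1$ between them which lies in the chain joins two junctions. Any other such path is an arc of some book, so it starts at an end of $\gamma$ or stops at an end of $\gamma'$. If $M$ contains no end of $\gamma'$, all these paths therefore start at junctions of $L$, and there are at most two. The case where $L$ contains no end of $\gamma$ is symmetric. If both contain an end, a path avoiding these two ends would have length at least $2(m-2)$, so again there are at most two.
\qed

\subsection{Cells}

Let $X_0$ be a structure with Property (S), and let $X_0\subseteq X_1\subseteq\cdots$ be structures with $X_{i+1}=X_i^+$. For convex $C\subseteq X_i$, we write $C^+$ for the union of $C$ with the arcs attached to its gaps. It is convex in $X_{i+1}$, as a path of length at most $m-1$ between its points cannot enter any other arc. Also $(C\cap C')^+=C^+\cap C'^+$.

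If there are at most two paths of length $m-1$ between two remote lines, the union of the lines and these paths is called their \emph{seed}. It is a pair of disjoint lines, a path of length $m+1$, or an apartment, and it has $\delta=2m$.

The \emph{cells} of $X_0$ are the seeds of its unsaturated remote pairs. The cells of $X_{i+1}$ are the $C^+$, for the cells $C$ of $X_i$, together with the seeds of the remote pairs lying neither in $X_i$ nor in any $C^+$. These seeds exist because a path from a new line starts at one of its two junctions. Each remote pair is either a saturated pair of $X_0$ or lies in a cell, and each cell is tight.

Call a convex subconfiguration \emph{small} if it contains no two remote lines, and either contains no gap or is the disjoint union of a point with a point or line. If $I$ is small and contains a gap, then $I^+$ is a path of length at most $m$. So $I^+$ is always small.

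\begin{prop}\label{prop:cells}
Cells are convex, and the intersection of two distinct cells is small.
\end{prop}
\proof
By induction we need only consider a new seed $S$. Each remote pair of lines in $S$ has seed $S$ and lies in no $C^+$. This needs an argument only if $S$ is an apartment. In $X_0$ it is Property (S). At a later stage, if two opposite lines of $S$ were saturated in $X_0$ or lay in some $C^+$, then $S$ would lie in $X_0$ or in $C^+$.

Two points of $S$ not on remote lines of $S$ are joined in $S$ by a path of length at most $m$. It follows that $S$ is convex, and that its intersection $I$ with another cell contains no remote lines.

Suppose that $I$ contains a gap $\{p,q\}$. Then $p\in L$ and $q\in M$ for remote lines $L,M$ of $S$. Let $x\in I$ be an inner point of a path of length $m-1$ between $L$ and $M$. By (U), $p$ and $q$ are not ends of this path. We may assume that $d(x,p)\leq m-1$. By convexity $I$ contains $L$ and the first inner junction of the path. This junction is at distance $m-1$ from $q$, so $I$ contains $M$, a contradiction. Hence $I\subseteq L\cup M$, and $I$ is small.
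\qed

The next proposition says that all cells can be extended independently.

\begin{prop}\label{prop:step}
Suppose that for each cell $C$ of $X_i$ the orthogonality has been extended so that $C^+$ is a structure. Then some orthogonality on $X_i^+$ extends that of $X_i$ and those of all $C^+$.

Suppose moreover that $\Lambda$ acts on $X_i^+$, preserving these data. Assume that (R1)--(R3) hold on $X_i$, and on each $C^+$ for its stabilizer, and that only the identity fixes both points of a gap of $X_i$. Then the extension can be chosen invariant, so that $X_i^+$ satisfies (R1)--(R3) and the same condition on gaps.
\end{prop}
\proof
A path of length at most $m$ between two points of $C^+$, one of which is new, lies in $C^+$ by convexity. So the prescribed relations are in accordance with distances in $X_i^+$.

Let $\gamma$ be the arc attached to a gap $\{p,q\}$, and $W$ the union of the cells containing $p$ and $q$. There are such cells, as lines through $p$ and $q$ are remote and unsaturated. The relation on $\gamma\times W$ is prescribed without ambiguity. Indeed, for two of these cells $C^+\cap C'^+$ is a path of length at most $m$, on which $\perp$ is determined by (D).

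We apply Procedure B with $X=X_i$ and $Y=\gamma$. A path as in (B2) passes through $p$ or $q$ and is determined by this point, so (B2) holds. For (B1), consider a path of length at most three from a point of $C$ to a point of $C'$, where both cells contain $p$ and $q$. Choose finite $U\subseteq C$ and $U'\subseteq C'$ with $\delta=2m$, each containing $p$, $q$, two remote lines and the respective end of the path. Then
$$\delta(U\cup U')\leq 4m-(2m-2)=2m+2.$$
If the path were not in $W$, adding it would give $\delta\leq m+6<2m$ by ($*$), which is impossible. So Proposition~\ref{prop:B} makes $X_i\cup\gamma$ a structure.

Two distinct gaps lie in at most one common cell, by Proposition~\ref{prop:cells}. If there is one, it prescribes the relation between their arcs. If not, we use Proposition~\ref{prop:C}. This proves the first assertion.

Now consider the action of $\Lambda$. By (R2), the stabilizer of a gap is trivial or generated by a reflection reversing its arc. So new lines have trivial stabilizers, and the only new points with a non-trivial stabilizer are midpoints fixed by a reflection. In particular (R1) persists.

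We apply Proposition~\ref{prop:B} to one arc in each orbit. If a reflection $\rho$ reverses $\gamma$, then no fixed point $x$ in a cell $C\ni p,q$ is orthogonal to the midpoint. For $\rho C=C$ this is (R3). Otherwise $x$ and the midpoint lie on the path $(C\cap\rho C)^+$, and are at distance $m$. So the symmetric version of Proposition~\ref{prop:B} applies.

Next we apply Proposition~\ref{prop:C} to one pair in each orbit of pairs of arcs without a common cell. The stabilizer $Q$ has order at most four, so it is abelian and contains at most one reflection. If two arcs do have a common cell, then their stabilizer preserves it, and (R2) and (R3) hold for them by assumption.

Finally, a gap of $X_i^+$ contains a new point, so by (R3) only the identity fixes both of its points.
\qed

\subsection{Construction of the polygon $F$}\label{section:constr}

We define structures $F_{i+1}=F_i^+$ recursively, with actions of $\Lambda$ satisfying (R1)--(R3) and the condition on gaps. As just seen, $\Lambda$ permutes the lines of the new arcs freely, so its action always extends to their loose points. Put $F_{-1}=\Sigma_0$. For all $i\geq0$, orthogonal points of $F_{i-1}$ are then at distance at most $m-1$ in $F_i$.

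Along the way we give one cell $C$ in each $\Lambda$-orbit of cells of $F_i$ a \emph{chart}. This is an embedding
$$\varphi:C\longrightarrow F_{i-1}$$
preserving orthogonality and non-orthogonality, which maps the seed from which $C$ grew into $\Sigma_0$, and its remote lines to opposite lines. We require $\varphi$ to be equivariant for an injective homomorphism $\theta$ from the stabilizer $Q$ of $C$ to $\Lambda$, such that $\iota\in Q$ is a reflection if and only if $\theta(\iota)$ is.

\begin{prop}\label{prop:chart}
Each new seed has a chart with values in $\Sigma_0$. Each chart $C\to F_{i-1}$ extends to an equivariant embedding of configurations $C^+\to F_i$ with tight image.
\end{prop}
\proof
Let $L,M$ be remote lines of a new seed. Only the identity fixes both: in $F_0$ by Proposition~\ref{prop:core}, and later because one of them is new. So the stabilizer of $\{L,M\}$ is trivial or generated by an involution $\iota$ interchanging them. By (R2), $\iota$ fixes all $k$ orthogonal pairs between $L$ and $M$ if it is a reflection, and none otherwise. In these two cases it acts on $L\cup M$ as $\sigma$, respectively $\sigma h$, acts on $L_0\cup M_0$.

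This gives the chart if the seed is $L\cup M$. If the seed is a path, then $\iota$ fixes its midpoint and is a reflection, and we map the seed onto $L_0\cup\gamma_0\cup M_0$.

If the seed is an apartment, we identify its cycle of junctions and lines with that of $\Sigma_0$. This defines an embedding $\theta:Q\to D$, and $Q$ permutes the lines freely. An involution in $Q$ either fixes two junctions, and then it and its image are reflections, or acts as the half-turn, and then neither is, by (R2) and (D). By the first paragraph we can extend the identification to the loose points on one pair of opposite lines in each $Q$-orbit, respecting $\perp$ and the stabilizer of the pair. We transport this by $Q$.

For the second assertion, the image of each gap of $C$ is joined in $F_i$ by a path of length at most $m-1$. Add these paths to $\varphi(C)$ one at a time. Assume that what we have so far is tight and isomorphic to the corresponding part of $C^+$. It does not contain the next path, since no such path joins the corresponding gap in that part. It is strong, so by ($*$) adding the path amounts to attaching an arc. This defines $\varphi$ equivariantly on the new junctions and lines. As $Q$ permutes the new lines freely, it extends to the loose points.
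\qed

The recursion is now as follows. We extend the charts of the cells of $F_i$ by Proposition~\ref{prop:chart}, and pull back the orthogonality of $F_i$, which is already known, to the $C^+$. This makes them structures satisfying (R1)--(R3) for their stabilizers, and we transport these relations by $\Lambda$. Proposition~\ref{prop:step} then yields $F_{i+1}$. Its cells have charts in $F_i$, by Proposition~\ref{prop:chart} again.

The union $F$ of the $F_i$ has no gaps, so it is a generalized $2m$-gon, on which $\Lambda$ acts. It is tight. It is also the hull of $L_0$ and $M_0$: this hull contains $\Theta_0$, hence its apartments, their books and so on, hence $F_0$, and then each $F_i$. The same holds for every saturated pair of $F_0$, since $\Lambda$ is transitive on such ordered pairs.

Call a structure \emph{uniform} if it has an apartment and no gaps, and for any two remote lines $L,M$ there is an isomorphism from their hull onto $F$ mapping $L$ to $L_0$ and $M$ to $M_0$.

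\begin{prop}\label{prop:uniform}
The polygon $F$ is uniform. Every structure $X_0$ with Property (S), which has an apartment and in which each saturated pair lies in a uniform substructure, is strong in some uniform structure.
\end{prop}
\proof
A substructure without gaps of its own is convex, by uniqueness of short paths. For a cell $C$, the union $C_\omega$ of $C,C^+,C^{++},\dots$ has no gaps. The charts embed it in $F$, and the image is convex and contains two opposite lines of $\Sigma_0$. So they give an isomorphism $C_\omega\to F$.

We prove the required property for remote pairs in $F_i$ by induction on $i\geq-1$. It holds for the saturated pairs of $F_0$, which include the remote pairs of $F_{-1}$. Any other remote pair of $F_i$ lies, up to $\Lambda$, in a cell $C$ with a chart. The isomorphism $C_\omega\to F$ maps its hull onto the hull of a remote pair in $F_{i-1}$. Hence $F$ is uniform.

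For the second assertion we run the same recursion from $X_0$, without a group, using charts with values in $F$. The limit has no gaps, and $X_0$ is strong in it. Each remote pair lies in a uniform substructure of $X_0$ or in some $C_\omega\cong F$. So the limit is uniform.
\qed

\section{Strongly transitive polygons}\label{section:hom}

\subsection{Amalgams}

\begin{prop}\label{prop:amalgam}
Let $A$ be a strong and convex subconfiguration of two uniform structures $\Gamma$ and $\Gamma'$. Then their disjoint union over $A$ lies in a uniform structure in which both are strong.
\end{prop}
\proof
Let $Z$ be this union. For finite $Y\subseteq Z$ we have
$$\delta(Y)=\delta(Y\cap\Gamma)+\delta(Y\cap\Gamma')-\delta(Y\cap A)\geq\max\{\delta(Y\cap\Gamma),\delta(Y\cap\Gamma')\}.$$
Suppose that $Y$ contains a cycle and that $\delta(Y)<2m$. The cycle lies in neither factor. So in each factor it contains a path with ends in $A$ and no line in $A$, which has length at least $m$ by convexity. This forces $Y\cap\Gamma$ and $Y\cap\Gamma'$ to be such paths of length exactly $m$. By convexity they meet $A$ only in their ends. Then $\delta(Y)=2(2m-1)-2(m-1)=2m$, a contradiction. So $Z$ is sparse, and both factors are strong in it.

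A path of length at most $m$ between points of $\Gamma$ lies in $\Gamma$, or is a path of length $m$ in $\Gamma'$ with ends in $A$. Hence both factors are convex, and their orthogonalities satisfy (D) and (U) in $Z$.

Let $L$ be a line not in $A$. Call a point of $A$ an \emph{exit} of $L$ if it is joined to $L$ by a path of length at most $(m-1)/2$ with no line in $A$. There are at most two exits. Otherwise $L$ and three such paths would form a configuration $Y$ with
$$\delta(Y)\leq 1+\tfrac52(m-1)<3(m-1)\leq\delta(Y\cap A).$$
If there are two exits, then $d(L,A)=(m-1)/2$, by convexity.

Let $L$ be a line of $\Gamma'$ and $M$ a line of $\Gamma$, neither in $A$. A path of length at most $m$ between them has a junction in $A$, and hence passes through an exit of $L$ or of $M$. If its ends are outside $A$, or if its length is $m-1$, it is determined by that exit. So Procedure B applies with $X=\Gamma$, $Y=\Gamma'$ and $W=A$, and it makes $Z$ a structure.

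There are at most two paths of length $m-1$ between $L$ and $M$. This is clear if each line has at most one exit. If $L$, say, has two, then every such path passes through an exit of $M$. So the saturated pairs of $Z$ are exactly the remote pairs inside a factor, and (S) follows from the convexity of the factors. Now apply Proposition~\ref{prop:uniform}.
\qed

\subsection{The limit}

A \emph{frame} of a uniform structure is a quadruple $(L,M,x,x')$, where $L,M$ are remote lines and $x,x'$ are distinct points of $L$. Frames correspond to apartments with a chosen incident junction $x$ and line $L$. The group $H$ acts on $F$, fixes $L_0$ and $M_0$, and is $2$-transitive on $L_0$. So for any two frames there is an isomorphism between the hulls of their lines which maps one frame to the other. These hulls are convex and tight, hence strong.

Let $f:A\to A'$ be an isomorphism between strong convex subconfigurations of a uniform structure $\Gamma$. Glue a second copy of $\Gamma$ to the first, identifying its copy of $A$ with $A'$ by means of $f$. Proposition~\ref{prop:amalgam} gives a uniform structure in which $f$ extends to an isomorphism from $\Gamma$ onto the second copy. Both copies are strong and convex in it.

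Starting with $\Gamma_0=F$, we use this step to build uniform structures $\Gamma_0\subseteq\Gamma_1\subseteq\cdots$, each strong in the next. For each pair of frames that appears we fix an isomorphism as above. There are countably many of these, so we can arrange to return to each of them infinitely often, alternately extending it and its inverse.

The union $\Gamma_\omega$ is a generalized $2m$-gon with $k$ points on each line. Each of the chosen isomorphisms extends to an automorphism of $\Gamma_\omega$. So its automorphism group is transitive on frames, that is, strongly transitive. In particular all points are on equally many lines. This number is infinite, because $\Gamma_\omega$ is infinite and has finite diameter and finite lines. This proves Theorem~\ref{thm:main}.
\qed

\end{document}
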